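\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\dxi}{\,\bar d\xi}
\newcommand{\Wick}[1]{\mathopen{:}#1\mathclose{:}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\Ent}{Ent}

\title{Fluctuation-induced first-order transitions\\
in weakly coupled $\phi^4$ models with cubic symmetry}
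\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $n$-component lattice $\phi^4$ models with cubic symmetry in dimensions two, three and four, for which Landau theory predicts a continuous transition. We prove that they have a first-order transition in a weak-coupling regime, as predicted by the Coleman--Weinberg mechanism, and we determine the transition point and the jumps to leading order. In dimension two, the result is uniform in the lattice spacing and passes to the continuum. In dimension three, the condition on the ratio of the couplings is optimal up to a logarithmic factor. The proof combines dyadic estimates on Wick powers with a variational formula and reflection positivity.
\end{abstract}

\leftline{\small 2020 {\it Mathematics Subject Classification.} 82B26, 81T08 (primary), 82B20, 60H30 (secondary)}

\section{Introduction}

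This work is concerned with fields $\varphi:\Z^d\to\R^n$, $n\ge2$, governed by the Hamiltonian
\begin{equation}\label{eq:H}
H(\varphi)=\frac12\sum_{\{x,y\}:\,|x-y|=1}|\varphi_x-\varphi_y|^2
+\sum_x\Bigl[\frac r2|\varphi_x|^2+\frac\lambda4\sum_i\varphi_{x,i}^4
+\frac g2\sum_{i<k}\varphi_{x,i}^2\varphi_{x,k}^2\Bigr]\;.
\end{equation}
Here $g,\lambda>0$, and $r\in\R$ plays the role of the temperature. If $g>\lambda$, the minima of the potential leave the origin continuously, along the coordinate axes, as $r$ becomes negative. Landau theory therefore predicts a continuous transition.

It has been believed since the 1970s that this prediction fails when $\lambda\ll g$. A non-zero mean of one component makes the other components massive, and the resulting change in their free energy can create a barrier. This mechanism was discovered by Sidney Coleman and Erick Weinberg in scalar electrodynamics~\cite{CW}, and by Bertrand Halperin, Tom Lubensky and Shang-keng Ma in superconductors~\cite{HLM}. It was worked out for scalar fields in~\cite{GW,Rud}. The model~\eqref{eq:H} has become a standard test case, studied for instance in~\cite{ASYZ}. These works are perturbative or numerical, and we are not aware of a proof that a weakly coupled $\phi^4$ model has such a transition.

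First-order transitions have been established in many other situations. The method of Roman Koteck\'y and Senya Shlosman~\cite{KS} applies when a large parameter produces a barrier at the scale of the lattice, see also~\cite{vES}. The work~\cite{BC} treats models whose mean-field theory already has a jump, and~\cite{Imb} treats $P(\phi)_2$ models whose classical potential has several wells. In~\cite{BCK}, Gaussian free energies are combined with chessboard estimates in order to select among degenerate ground states. For the one-component model, symmetry breaking in the continuum was proved by James Glimm, Arthur Jaffe and Thomas Spencer in dimension two~\cite{GJS}, and by Ajay Chandra, Trishen Gunaratnam and Hendrik Weber in dimension three~\cite{CGW}. There, as in the semiclassical results~\cite{GST,KM}, the wells are those of the classical potential. In our case, the coexisting wells and the barrier between them are absent from the classical potential.

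The purpose of this work is to prove the prediction for~\eqref{eq:H}. The main result, Theorem~\ref{thm:main}, shows that a symmetric state coexists with $2n$ ordered states, and gives the jumps of the magnetisation and of the energy. By Corollary~\ref{cor:range}, it applies for small $g$ whenever $\lambda/g^2$ exceeds a fixed constant and
\[
\lambda\le cg\quad(d=2)\;,\qquad
\lambda\le cg|\log g|^{-C}\quad(d=3)\;,\qquad
\lambda\le cg^2|\log g|\quad(d=4)\;.
\]
The masses generated at the transition can be arbitrarily small in lattice units, so that renormalisation is needed. Corollary~\ref{cor:cont} covers the two-dimensional continuum model.

Our starting point is the analysis of a pitchfork bifurcation in a singular SPDE by Nils Berglund and Rita Nader~\cite{BN}. Building on~\cite{DPD}, they split the field into its spatial mean, a Gaussian part and a remainder. They control the Wick powers of the Gaussian part one dyadic scale at a time, using the binomial formula, the martingale property of Hermite polynomials and the equivalence of moments. The remainder is then small, and the mean solves a finite-dimensional problem. We use the same splitting and the same three tools, but we let the mass of the Gaussian part depend on the mean. The change in the Wick constant then competes with the quartic term, and turns the supercritical pitchfork into a subcritical one. In place of the dynamics, we use the variational method of Nikolay Barashkov and Massimiliano Gubinelli~\cite{BG}, including their shift by the cubic Wick power. As in~\cite{CGW}, reflection positivity converts the resulting bounds into a Peierls argument.

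Section~\ref{sec:results} introduces the effective potential and states the results. Section~\ref{sec:proof1} proves Theorem~\ref{thm:eff} on constrained free energies, and Section~\ref{sec:proof2} deduces the other results from it. The appendices deal with dyadic averages, Wick calculus and two technical lemmas.

\section{Set-up and main results}\label{sec:results}

\subsection{A family of weakly coupled models}

Fix $d\in\{2,3,4\}$ and $n\ge2$. Constants $c,C>0$, and those implicit in $\lesssim$, depend only on $d$ and $n$. For a lattice spacing $a$, let
\[
\omega_a(\xi)=2a^{-2}\sum_{j=1}^d(1-\cos a\xi_j)\;.
\]
Functions of $\omega_a$ are integrated over $[-\pi/a,\pi/a]^d$ against $\dxi=(2\pi)^{-d}d\xi$. We define the mass $M$ by
\begin{equation}\label{eq:gap}
\frac{\lambda}{g^2}=2(n-1)\int_0^1\!\!\int\frac{s\dxi\,ds}{(\omega_1+sM^2)^2}\;.
\end{equation}
Since $d\le4$, the right-hand side decreases from $+\infty$ to $0$ as $M$ increases, so that $M>0$ is well defined. Set
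\[
v=\frac M{\sqrt g}\;,\qquad \eta=gM^{d-4}\;,\qquad
\Lambda=\begin{cases}1&\text{if }d=2\;,\\ \log(e/M)&\text{if }d=3\;,\\ 1/M&\text{if }d=4\;.\end{cases}
\]
The quantity $v$ will be the jump of the magnetisation, and $\eta$ is the coupling at scale $M$.

\begin{assumption}[Weak coupling]\label{ass}
One has $M\le1$, $\eta\le\eta_0$ and $\Lambda\le\eta^{-\eps}$.
\end{assumption}

Here $\eps>0$ is a small constant, depending only on $d$ and $n$, which is fixed in Section~\ref{sec:proof1}. The constant $\eta_0>0$ is taken sufficiently small. In statements involving a tolerance $\delta$, it may depend on $\delta$.

\subsection{Wick renormalisation and the effective potential}

We measure lengths in units of $1/M$, by setting $a=M$ and $\phi(ax)=a^{1-d/2}\varphi_x$. Let $\ell$ be the smallest number of the form $2^ja$ such that $\ell\ge\eta^{-\eps}$. We work on tori $\T=(a\Z/L\Z)^d$ with $L\in2\ell\N$, divided into cubes $Q$ of side $\ell$, called \emph{blocks}. We write $\int_\T=a^d\sum_{x\in\T}$ and $|\T|=L^d$. Averages over $\T$ and $Q$ are denoted by $\av$ and $\av_Q$. The operators $\nabla$ and $\Delta$ are finite differences of step $a$, and $\omega=\omega_a$.

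For a polynomial $V$ on $\R^n$ and variances $c_1,\dots,c_n$, Wick ordering is defined by
\[
\Wick V=\exp\Bigl(-\frac12\sum_ic_i\partial_i^2\Bigr)V\;.
\]
Thus $\Wick{\phi^\alpha}$ is a product of Hermite polynomials. We write $\Wick V_*$ if all variances equal $c_*=\int(\omega+1)^{-1}\dxi$. Up to an additive constant, \eqref{eq:H} becomes
\[
H_\rho(\phi)=\int_\T\Bigl[\frac12|\nabla\phi|^2+\Wick{V_\rho(\phi)}_*\Bigr]\;,\qquad
V_\rho(\phi)=\frac{\eta\rho}2|\phi|^2+P(\phi)\;,
\]
where
\[
P(\phi)=\frac{\kappa\eta^2}4\sum_i\phi_i^4+\frac\eta2\sum_{i<k}\phi_i^2\phi_k^2\;,\qquad
\kappa=\frac{\lambda M^{4-d}}{g^2}=2(n-1)\int_0^1\!\!\int\frac{s\dxi\,ds}{(\omega+s)^2}\;,
\]
and $\rho$ is related to $r$ by
\begin{equation}\label{eq:r}
r=M^{d-2}\bigl[g\rho-(3\lambda+(n-1)g)c_*\bigr]\;.
\end{equation}
Note that $\sqrt\eta\,\phi=\varphi/v$. The Gibbs measure on $\T$, proportional to $e^{-H_\rho}$, is denoted by $\Prob_\rho$, and its expectation by $\E_\rho$.

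If $\phi_1$ is close to a constant $p_1$, the other components acquire the squared mass $t=\eta p_1^2$. This suggests the \emph{effective potential}
\begin{equation}\label{eq:Phi}
\Phi_\rho(t)=\frac{\rho t}2+\frac{\kappa t^2}4
+\frac{n-1}2\int\Bigl[\log\Bigl(1+\frac t\omega\Bigr)-\frac t{\omega+1}\Bigr]\dxi\;.
\end{equation}
Let $\rho_*$ be defined by $\Phi_{\rho_*}(1)=0$, and let $r_*$ be the corresponding value of $r$.

\begin{lemma}\label{lem:Phi}
One has $c\le\kappa\lesssim\ell$ and $|\rho_*|\lesssim\ell$. Furthermore,
\[
\Phi_\rho(t)=\tfrac12(\rho-\rho_*)t+\Phi_{\rho_*}(t)\;,\qquad
\Phi_{\rho_*}(t)\ge ct\min\{|t-1|,(t-1)^2\}\quad\forall t\ge0\;.
\]
\end{lemma}

\subsection{Main results: constrained free energies}

For $p\in\Z^n$, we say that a block $Q$ \emph{lies in the cell $p$} if $\av_Q\phi\in p+[-\frac12,\frac12)^n$. Let $B_p$ be the event that all blocks lie in the cell $p$, and set
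\[
f_L(\rho)=-\frac1{|\T|}\log\int e^{-H_\rho}\,d\phi\;,\qquad
F_L(\rho,p)=-\frac1{|\T|}\log\int_{B_p}e^{-H_\rho}\,d\phi\;.
\]
Write $z=\sqrt\eta\,p$ and $t_p=\max_iz_i^2$. Given a constant $C_1$, we call $p$ \emph{regular} if $|z|^2\le\ell^{C_1}$ and at most one component of $z$ exceeds $\eta^{1/8}$ in absolute value.

\begin{theorem}[Validity of the effective potential]\label{thm:eff}
Let Assumption~\ref{ass} hold. There are a constant $C_1$, a length $L_0(\eta)$ independent of $a$, and a normalisation $K=K(a,\eta,L)$, such that for $L\ge L_0$, $|\rho-\rho_*|\le2$ and $p\in\Z^n$,
\begin{align}
f_L(\rho)-K&\le\min\{\Phi_\rho(0),\Phi_\rho(1)\}+\ell^{-1}\;,\label{eq:upper}\\
F_L(\rho,p)-K&\ge\begin{cases}\Phi_\rho(t_p)-\ell^{-1}&\text{if $p$ is regular}\;,\\
4+4|z|^2&\text{otherwise}\;.\end{cases}\label{eq:lower}
\end{align}
\end{theorem}

\subsection{Main results: concentration around the minima}

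To each block we associate its magnetisation and its renormalised energy,
\[
y_Q=(z_Q,e_Q)=\bigl(\sqrt\eta\,\av_Q\phi,\ \eta\av_Q\Wick{|\phi|^2}_*\bigr)\;.
\]
Let $\mathbf e_1,\dots,\mathbf e_n$ be the canonical basis of $\R^n$. For $\tau\in\{0,\pm1,\dots,\pm n\}$, define $y^\tau=(z^\tau,e^\tau)$ by $y^0=(0,0)$ and $y^{\pm i}=(\pm\mathbf e_i,1)$. Given $\delta\in(0,\frac1{10})$, a block is \emph{of type $\tau$} if $|z_Q-z^\tau|\le\delta$ and $|e_Q-e^\tau|\le3\delta$. It is \emph{bad} if it has no type.

\begin{theorem}[Concentration estimate for block averages]\label{thm:conc}
Let $\delta\in(0,\frac1{10})$. There is $\sigma_0\in(0,\delta)$ such that under Assumption~\ref{ass}, for $L\ge L_0$, $|\rho-\rho_*|\le2\sigma_0$ and all blocks $Q,Q'$,
\begin{align}
\E_\rho\bigl[(1+|y_Q|)1_{\{Q\text{ is bad}\}}\bigr]&\le e^{-\ell}\;,\label{eq:c1}\\
\Prob_\rho\{Q\text{ and }Q'\text{ are of the same type}\}&\ge1-e^{-\ell}\;.\label{eq:c2}
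\end{align}
Moreover, the probability that $Q$ is of type $0$ is at least $1-e^{-\ell}$ for $\rho=\rho_*+\sigma_0$, and at most $e^{-\ell}$ for $\rho=\rho_*-\sigma_0$.
\end{theorem}

\subsection{The first-order transition}

We now return to the variables of~\eqref{eq:H}. Gibbs measures are understood in the DLR sense, with weight $e^{-H}$. The free energy per site $f(r)$ exists by superstability~\cite{LP}, and is concave in $r$.

\begin{theorem}[First-order transition]\label{thm:main}
Let $\delta\in(0,1)$, and let Assumption~\ref{ass} hold. There is $r_c$, with $|r_c-r_*|\le\delta gM^{d-2}$, at which the model has $2n+1$ translation-invariant Gibbs measures $\langle\cdot\rangle^0$, $\langle\cdot\rangle^{\pm1},\dots,\langle\cdot\rangle^{\pm n}$ satisfying
\begin{gather*}
\langle\varphi_0\rangle^0=0\;,\qquad
\bigl|\langle\varphi_0\rangle^{\pm i}\mp v\,\mathbf e_i\bigr|\le\delta v\;,\\
\bigl|\langle|\varphi_0|^2\rangle^{\pm i}-\langle|\varphi_0|^2\rangle^0-v^2\bigr|\le\delta v^2\;.
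\end{gather*}
The left and right derivatives of $f$ at $r_c$ differ by at least $\frac12(1-\delta)v^2$.
\end{theorem}

Let $\kappa_d$ be the value of the right-hand side of~\eqref{eq:gap} at $M=1$.

\begin{cor}\label{cor:range}
There is a constant $C$, and for every $\delta$ a constant $c_\delta>0$, such that Theorem~\ref{thm:main} applies whenever $g\le c_\delta$ and
\[
\kappa_dg^2\le\lambda\le c_\delta\times\begin{cases}g&\text{if }d=2\;,\\ g|\log g|^{-C}&\text{if }d=3\;,\\ g^2|\log g|&\text{if }d=4\;.\end{cases}
\]
As $\lambda/g^2\to\infty$, one has, for $d=2$, $3$ and $4$ respectively,
\[
M^2\sim\frac{(n-1)g^2}{2\pi\lambda}\;,\qquad
M\sim\frac{(n-1)g^2}{6\pi\lambda}\;,\qquad
M\asymp\exp\Bigl\{-\frac{8\pi^2\lambda}{(n-1)g^2}\Bigr\}\;.
\]
\end{cor}

The last relation is the dimensional transmutation of~\cite{CW}.

For $d=2$, the continuum model with couplings $g,\lambda$ can be rescaled so that $\kappa=(n-1)/(2\pi)$ and $\eta=\lambda/(\kappa g)$. Its free energy on the continuous torus of side $L$ is
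\[
f^{\rm c}_L(\rho)=-L^{-2}\log\E\exp\Bigl\{-\int\Wick{V_\rho(\phi)-\tfrac12|\phi|^2}_*\Bigr\}\;.
\]
Here $\phi$ consists of $n$ independent Gaussian free fields of unit mass, and Wick ordering refers to the unit-mass covariance on the plane. In this limit, $\rho_*=-(n-1)/(2\pi)$.

\begin{cor}[The continuum model]\label{cor:cont}
Let $d=2$, $\delta\in(0,1)$ and $\eta\le\eta_0$. The functions $f_L^{\rm c}-f_L^{\rm c}(\rho_*)$, with $L$ a large power of $2$, are equicontinuous in a neighbourhood of $\rho_*$. Each of their limits as $L\to\infty$ has a point, within $\delta$ of $\rho_*$, at which its derivative jumps by at least $\frac12(1-\delta)$.
\end{cor}

\begin{remark}
Some condition of the form $\lambda\le cg$ is necessary. For $n=2$ and $g=3\lambda$, a rotation by $\pi/4$ decouples~\eqref{eq:H} into two one-component models, whose transition is continuous for $d\ge3$~\cite{GPPS}.
\end{remark}

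\begin{remark}
Because of the logarithm in Corollary~\ref{cor:range}, we do not reach the continuum limit for $d=3$. We do not treat gauge fields. We also do not prove that $\langle\cdot\rangle^0$ is extremal. The proof only shows that its ergodic components have magnetisation at most $\delta v$.
\end{remark}

\section{Proof of Theorem~\ref{thm:eff}}\label{sec:proof1}

For random fields on $\T$, we write
\[
\norm F_q=(\E\av|F|^q)^{1/q}\;,\qquad (F,G)=\E\av(F\cdot G)\;.
\]
The symbol $\Theta$ stands for a quantity bounded by $C\ell^C$, with $C$ independent of $\eps$. It may change from line to line. Only finitely many such quantities occur, and $\ell\le2\eta^{-\eps}$. We can thus choose $\eps$, and then $\eta_0$, such that all of them satisfy
\begin{equation}\label{eq:small}
\eta^{1/24}\Theta\le\ell^{-2}\;.
\end{equation}
In particular, $\kappa\eta^2\le\eta$. Set $\mu=\ell^{-2}$. Since $\Lambda\le\ell$, we have
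\begin{equation}\label{eq:bubble}
\int(\omega+y)^{-2}\dxi\lesssim y^{-1}\qquad\text{for }0<y\le\mu^2\;.
\end{equation}

\subsection{The Gaussian part and its mass}

Fix $p\in\R^n$ and $t\in[0,\ell^{C_1}]$. The constants in $\Theta$ may depend on $C_1$, except when $t=0$. Define
\[
m_1^2=\mu^2\;,\qquad m_i^2=\mu^2+t\quad(i\ge2)\;,\qquad C_i=(-\Delta+m_i^2)^{-1}\;.
\]
We also write $C_i(x)$ for the kernel of $C_i$, and we set $\mathsf C=\operatorname{diag}(C_1,\dots,C_n)$ and $c_i=C_i(0)$. (The constant $C_1$ of Theorem~\ref{thm:eff} only ever appears as an exponent of $\ell$.)

All masses are at least $\mu$. By Poisson summation, the $c_i$, the integrals $\int_\T C_i(x)C_k(x)$ and the log-determinants per unit volume converge to the corresponding Fourier integrals as $L\to\infty$, uniformly in $a$ and $t$. We choose $L_0(\eta)$ such that the differences are below $\eta$. They are only ever multiplied by $\Theta$, and we omit them.

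From now on, $\Wick\cdot$ refers to the variances $c_i$. By~\eqref{eq:bubble}, $b_i=c_i-c_*$ satisfies $|b_i|\le\Theta$. We have $\Wick{V_\rho}_*=\Wick V$, where
\begin{gather}
V=\exp\Bigl(\frac12\sum_ib_i\partial_i^2\Bigr)V_\rho=P+\frac12\sum_iA_i\phi_i^2+A_0\;,\nonumber\\
A_i=\eta\rho+3\kappa\eta^2b_i+\eta\sum_{k\ne i}b_k\;,\qquad |A_0|+|A_i|\le\eta\Theta\;.\label{eq:A}
\end{gather}

Let $(\psi(s))_{0\le s\le1}$ be a Brownian motion in $(\R^n)^\T$ with covariance $s\mathsf C$. Write $\psi=\psi(1)$, and let $\Gamma$ be the law of $p+\psi$. Define the fields
\[
X_i(s)=\Wick{\partial_iP(\psi(s))}\;,\qquad Y=\mathsf C\int_0^1X(s)\,ds\;,\qquad\Psi=\psi-Y\;,
\]
where $X(s)$ is Wick ordered with the variances $sc_i$. Then $X$ is a martingale, see Appendix~\ref{app:wick}. The law of $\Psi$ is symmetric and translation invariant. Set
\[
\cS=\frac12\int_0^1(X(s),\mathsf CX(s))\,ds\;,
\]
and let $\cS_0$ be the same quantity with all masses equal to $1$.

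For a probability measure $\nu$ on $(\R^n)^\T$, define
\begin{align*}
\cF(\nu)={}&\cS_0+\frac12\sum_i\int\log\Bigl(1+\frac{m_i^2}\omega\Bigr)\dxi+\frac{\Ent(\nu|\Gamma)}{|\T|}\\
&+\E_\nu\av\Bigl[\Wick{V(\phi)}-\frac12\sum_im_i^2(\phi_i-p_i)^2\Bigr]\;,
\end{align*}
where $\Ent$ denotes relative entropy. By the Gibbs variational principle, there is a constant $K$, independent of $\rho$, $p$ and $t$, such that
\begin{equation}\label{eq:gibbs}
f_L(\rho)-K=\min_\nu\cF(\nu)\;,\qquad F_L(\rho,p)-K=\cF(\nu_p)\;,
\end{equation}
where $\nu_p=\Prob_\rho(\cdot\,|B_p)$ for $p\in\Z^n$. The measure $\nu_p$ has a bounded density with respect to $\Gamma$.

\subsection{Martingale shift and Wick powers}

We use the following representation of the entropy.

\begin{prop}[\cite{Fol,Leh}]\label{prop:fol}
If $u$ is an adapted process, the law $\nu$ of $p+\psi+\int_0^1u(s)\,ds$ satisfies
\[
\frac{\Ent(\nu|\Gamma)}{|\T|}\le\frac12\int_0^1(u(s),\mathsf C^{-1}u(s))\,ds\;.
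\]
Every $\nu$ of finite relative entropy is of this form, on a suitable filtered probability space, with equality in the bound.
\end{prop}

Given $u$, we set $u'=u+\mathsf CX$, $w=\int_0^1u'(s)\,ds$ and $W=p+w$. The field then splits as
\[
\phi=p+\Psi+w=W+\Psi\;.
\]
Let $\Xi_i=\Wick{\partial_iP(\Psi)}-X_i(1)$, and define
\begin{align*}
T_1&=\sum_i\bigl(\Psi_i,\partial_iV(W)-m_i^2w_i\bigr)\;,&
T_3&=(\Xi,w)\;,\\
T_2&=\sum_{|\alpha|=2}\frac1{\alpha!}\bigl(\Wick{\Psi^\alpha},\partial^\alpha V(W)\bigr)-\frac12\sum_im_i^2\,\E\Wick{\Psi_i^2}\;,&
T_4&=\E\Wick{P(\Psi)}+\cS+\cS_0\;.
\end{align*}
Finally, set
\[
\cG=\frac12\sum_iG(m_i^2)\;,\qquad
G(y)=\int\Bigl[\log\Bigl(1+\frac y\omega\Bigr)-\frac y{\omega+y}\Bigr]\dxi\ge0\;.
\]

\begin{lemma}\label{lem:dec}
If $\nu_p$ is represented with equality in Proposition~\ref{prop:fol}, then
\begin{equation}\label{eq:dec}
\cF(\nu_p)\ge\cG+\tfrac12\norm{\nabla w}_2^2+\E\av V(W)+T_1+T_2+T_3+T_4\;.
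\end{equation}
For the law of $p+\Psi$, the reverse inequality holds with $w=0$.
\end{lemma}

\begin{proof}
Since $X$ is a martingale and $u'$ is adapted, $\int_0^1(u',X)\,ds=(w,X(1))$. By Jensen's inequality,
\begin{align*}
\frac12\int_0^1(u,\mathsf C^{-1}u)\,ds
&=\frac12\int_0^1(u',\mathsf C^{-1}u')\,ds-(w,X(1))+\cS\\
&\ge\frac12\norm{\nabla w}_2^2+\frac12\sum_im_i^2\norm{w_i}_2^2-(w,X(1))+\cS\;,
\end{align*}
with equality if $u'=0$. The binomial formula gives
\[
\Wick{V(\phi)}=\sum_\alpha\frac{\partial^\alpha V(W)}{\alpha!}\Wick{\Psi^\alpha}\;,\qquad
(\phi_i-p_i)^2=\Wick{\Psi_i^2}+c_i+2\Psi_iw_i+w_i^2\;.
\]
The terms with $|\alpha|=4$ add up to $\Wick{P(\Psi)}$. Those with $|\alpha|=3$ add up to $\sum_iW_i\Wick{\partial_iP(\Psi)}$. Since $\Wick{\partial_iP(\Psi)}$ has mean zero by symmetry, they contribute $(w,X(1))+T_3$. On adding everything, the terms $(w,X(1))$ and $m_i^2\norm{w_i}_2^2$ cancel.
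\end{proof}

Let $a_j=2^ja$, and let $J$ be such that $a_J\in[1,2)$. We denote by $\Pi_j$ the operator that averages over dyadic cubes of side $a_j$. The next lemma is proved in Appendix~\ref{app:tech}.

\begin{lemma}[Dyadic bounds on Wick powers]\label{lem:wick}
For $|\alpha|=2$ and $0\le j\le J$,
\begin{gather*}
\norm{\Pi_j\Psi}_{24}\le\Theta a_j^{-1/2}\;,\qquad
\sum_{j=0}^Ja_j\norm{\Pi_j\Wick{\Psi^\alpha}}_4\le\Theta\;,\qquad
\sum_{j=0}^Ja_j\norm{\Pi_j\Xi}_4\le\eta\Theta\;,\\
\norm Y_2+|\E\Wick{\Psi^\alpha}|+|T_4|\le\eta\Theta\;.
\end{gather*}
\end{lemma}

Together with Lemma~\ref{lem:pair}, this shows that for any random field $F$,
\begin{align}
|(\Wick{\Psi^\alpha},F)|+\eta^{-1}|(\Xi_i,F)|&\le\Theta\bigl(\norm F_{4/3}+\norm{\nabla F}_{4/3}\bigr)\;,\label{eq:p1}\\
|(\Psi_i,F)|&\le\Theta\bigl(\norm F_{6/5}+\norm{\nabla F}_1^{3/4}\norm F_{6/5}^{1/4}\bigr)\;.\label{eq:p2}
\end{align}

\subsection{An a priori bound on the remainder}

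Let $p\in\Z^n$, and represent $\nu_p$ as in Lemma~\ref{lem:dec}. The field $w=\phi-p-\Psi$ has moments of all orders, so that
\[
N=1+\norm{\nabla w}_2^2+\norm{P(W)}_1
\]
is finite.

On $B_p$, the block averages of $w+\Psi$ lie in $[-\frac12,\frac12]^n$. Those of $\psi_i$ have variance at most $\mu^{-2}\ell^{-d}\le\ell^2$, and $\norm Y_2\le1$. The Poincar\'e inequality on blocks therefore yields
\begin{equation}\label{eq:w2}
\norm w_2\lesssim\ell\,(1+\norm{\nabla w}_2)\;,\qquad|\E\av w_i|\le\tfrac12\;.
\end{equation}
The form of $P$, the bound $\kappa\ge c$ and the second inequality in~\eqref{eq:w2} give
\begin{equation}\label{eq:w4}
\norm W_4+|p|+\norm w_4\lesssim\eta^{-1/2}N^{1/4}\;,\qquad
\norm{W_iW_k}_2\lesssim\eta^{-1/2}N^{1/2}\quad(i\ne k)\;.
\end{equation}

\begin{prop}\label{prop:apriori}
One has $|T_2|+|T_3|+|T_4|\le\eta^{1/2}\Theta N^{3/4}$ and $\cF(\nu_p)\ge\frac14N-\Theta$.
\end{prop}

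\begin{proof}
For $|\alpha|=2$, the field $F=\partial^\alpha V(W)-\partial^\alpha V(p)$ satisfies
\[
\norm F_{4/3}+\norm{\nabla F}_{4/3}\lesssim\eta\bigl(\norm w_2+\norm{\nabla w}_2\bigr)\bigl(\norm W_4+|p|\bigr)\le\eta^{1/2}\Theta N^{3/4}\;.
\]
The constants $\partial^\alpha V(p)$ and $m_i^2$ are bounded by $\Theta N^{1/2}$, and they multiply $\E\Wick{\Psi^\alpha}$. The first claim thus follows from~\eqref{eq:p1}, \eqref{eq:w2} and Lemma~\ref{lem:wick}.

Next, let $F=\partial_iV(W)-m_i^2w_i$, that is,
\[
F=\kappa\eta^2W_i^3+\eta\sum_{k\ne i}W_iW_k^2+A_iW_i-m_i^2w_i\;.
\]
By~\eqref{eq:w4},
\[
\eta\norm{W_iW_k^2}_{4/3}\le\eta\norm{W_iW_k}_2\norm{W_k}_4\lesssim N^{3/4}\;,\qquad
\eta\norm{\nabla w}_2\norm W_4^2\lesssim N\;.
\]
Bounding the other terms by~\eqref{eq:A}, \eqref{eq:w2} and~\eqref{eq:w4}, we obtain
\begin{equation}\label{eq:Fcrude}
\norm F_{4/3}\le\Theta N^{3/4}\;,\qquad\norm{\nabla F}_1\le\Theta N\;.
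\end{equation}
Hence $|T_1|\le\Theta N^{15/16}$ by~\eqref{eq:p2}. Since $\E\av V(W)\ge\norm{P(W)}_1-\Theta N^{1/2}$, the bound~\eqref{eq:dec} gives $\cF(\nu_p)\ge\frac12N-\Theta N^{15/16}$. Young's inequality concludes the proof.
\end{proof}

\subsection{Identification of the effective potential}

We first record the identity
\begin{equation}\label{eq:id}
\cG+\frac t2\bigl(\rho+(n-1)b_2\bigr)+\frac{\kappa t^2}4=\Phi_\rho(t)+O(\mu^2)\;.
\end{equation}
Indeed, the difference between $G(\mu^2+t)+tb_2$ and the integral in~\eqref{eq:Phi} is the integral defining $G(\mu^2)$, with $\omega$ replaced by $\omega+t$. It thus lies in $[0,G(\mu^2)]$. Moreover $G'(y)=y\int(\omega+y)^{-2}\dxi$, so that $G(\mu^2)\lesssim\mu^2$ by~\eqref{eq:bubble}.

\begin{proof}[Proof of~\eqref{eq:upper}]
Take $t\in\{0,1\}$, $p=\sqrt{t/\eta}\,\mathbf e_1$ and $w=0$. Then $T_1=T_3=0$, while $|T_2|+|T_4|\le\eta\Theta$ by Lemma~\ref{lem:wick}. By~\eqref{eq:A},
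\[
V(p)=\frac t2\bigl(\rho+(n-1)b_2\bigr)+\frac{\kappa t^2}4+O(\eta\Theta)\;.
\]
The claim follows from~\eqref{eq:gibbs}, Lemma~\ref{lem:dec}, \eqref{eq:id} and~\eqref{eq:small}.
\end{proof}

\begin{proof}[Proof of~\eqref{eq:lower}]
By~\eqref{eq:w4}, we have $N\ge c|z|^4$. Applying Proposition~\ref{prop:apriori} with $t=0$, we can therefore fix the exponent $C_1$ such that $\cF(\nu_p)\ge4+4|z|^2$ whenever $|z|^2>\ell^{C_1}$.

Assume now that $|z|^2\le\ell^{C_1}$. We permute the components so that $|p_1|$ is maximal, and we choose $t=t_p=\eta p_1^2$. Note that $\Phi_\rho(t)\le\Theta$. If $N$ exceeds a sufficiently large power of $\ell$, Proposition~\ref{prop:apriori} shows that $\cF(\nu_p)$ is larger than both $\Phi_\rho(t)$ and $4+4|z|^2$. It remains to consider the case $N\le\Theta$. We show that $p$ is then regular, and that the first bound in~\eqref{eq:lower} holds.

\smallskip\noindent\emph{Step 1: the mean is close to an axis.}
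For $i\ne k$, we average the identity
\[
p_ip_k=W_iW_k-p_iw_k-p_kw_i-w_iw_k
\]
and use~\eqref{eq:w2} and~\eqref{eq:w4}. This gives the first of the bounds
\begin{equation}\label{eq:axis}
|p_ip_k|\le\eta^{-1/2}\Theta\;,\qquad\norm{w_iw_k}_2\le\eta^{-1/2}\Theta\;.
\end{equation}
The second one then follows from the same identity. For $k\ge2$ we get $z_k^2\le\eta|p_1p_k|\le\eta^{1/2}\Theta$, so that $p$ is regular.

\smallskip\noindent\emph{Step 2: the terms linear in $\Psi$.}
Since $\E\Psi=0$, we have $T_1=\sum_i(\Psi_i,F_i)-\mu^2(\Psi,w)$, where
\begin{align*}
F_i&=\partial_iV(W)-\partial_iV(p)-(m_i^2-\mu^2)w_i\\
&=\sum_k\bigl[\partial_i\partial_kV(p)-t1_{\{i=k\ne1\}}\bigr]w_k+\frac12\sum_{k,l}\partial_i\partial_k\partial_lP(p)\,w_kw_l+\partial_iP(w)\;.
\end{align*}
By~\eqref{eq:axis} and the choice of $t$, the coefficients in square brackets are bounded by $\eta^{1/2}\Theta$. So are the third derivatives of $P$ at $p$. Interpolating between $\norm w_2\le\Theta$ and $\norm w_4\le\eta^{-1/2}\Theta$, we find
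\[
\norm w_{12/5}^2\le\eta^{-1/3}\Theta\;,\qquad\norm w_3\le\eta^{-1/3}\Theta\;.
\]
Furthermore,
\[
\norm{\partial_iP(w)}_{6/5}\le\kappa\eta^2\norm w_4^3+\eta\sum_{k\ne i}\norm{w_iw_k}_2\norm{w_k}_3\le\eta^{1/6}\Theta\;.
\]
It follows that $\norm{F_i}_{6/5}\le\eta^{1/6}\Theta$. As in~\eqref{eq:Fcrude}, we have $\norm{\nabla F_i}_1\le\Theta$. Hence $|(\Psi_i,F_i)|\le\eta^{1/24}\Theta$ by~\eqref{eq:p2}.

For the remaining term, we have $|(Y,w)|\le\eta\Theta$. The Cauchy--Schwarz inequality, \eqref{eq:bubble} and~\eqref{eq:w2} give
\begin{align*}
\mu^2|(\psi,w)|&\le\mu^2\bigl(\psi,(-\Delta+\mu^2)^{-1}\psi\bigr)^{1/2}\bigl(\norm{\nabla w}_2+\mu\norm w_2\bigr)\\
&\lesssim\mu\,(1+\norm{\nabla w}_2)\;.
\end{align*}
Altogether, $T_1\ge-\frac14\norm{\nabla w}_2^2-C\mu-\eta^{1/24}\Theta$.

\smallskip\noindent\emph{Step 3: the classical term.}
By~\eqref{eq:w2}, we have $\norm{W_1}_4\ge|p_1|-\frac12$ and $\norm{W_i}_2^2=p_i^2+O(\Theta\eta^{-1/2})$. We drop all quartic terms except $W_1^4$, and use~\eqref{eq:A} and Step~1. This yields
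\[
\E\av V(W)\ge\frac{\kappa t^2}4+\frac t2\bigl(\rho+(n-1)b_2\bigr)-\eta^{1/2}\Theta\;.
\]
We insert this bound, Step~2 and Proposition~\ref{prop:apriori} in~\eqref{eq:dec}. By~\eqref{eq:id} and~\eqref{eq:small},
\[
\cF(\nu_p)\ge\Phi_\rho(t)-C\mu-\eta^{1/24}\Theta\ge\Phi_\rho(t)-\ell^{-1}\;.\qedhere
\]
\end{proof}

\section{Proof of the concentration results}\label{sec:proof2}

The measure $\Prob_\rho$ is reflection positive with respect to the planes separating blocks. We use two consequences. The \emph{chessboard estimate}~\cite{FILS} states that for any family $\mathcal Q$ of distinct blocks and any non-negative functions $\chi_Q$,
\begin{equation}\label{eq:chess}
\E_\rho\prod_{Q\in\mathcal Q}\chi_Q(y_Q)\le\prod_{Q\in\mathcal Q}\mathfrak z(\chi_Q)\;,\qquad
\mathfrak z(\chi)=\Bigl(\E_\rho\prod_{\text{all }Q}\chi(y_Q)\Bigr)^{\ell^d/|\T|}\;.
\end{equation}
\emph{Gaussian domination}~\cite{FSS} states that for any $\R^n$-valued function $h$ on edges,
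\begin{equation}\label{eq:gd}
\E_\rho\exp\Bigl\{\int_\T h\cdot\nabla\phi\Bigr\}\le\exp\Bigl\{\frac12\int_\T|h|^2\Bigr\}\;.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:conc}}

Let $\sigma=\rho-\rho_*$ and $\sigma_0=c'\delta^2$, with $c'$ small. For $p\in\Z^n$, set
\[
\chi_{p,\pm}(y_Q)=1_{\{Q\text{ lies in the cell }p\}}\exp\bigl\{\pm\tfrac12\ell^d(e_Q-t_p)\bigr\}\;.
\]
Multiplying $e^{-H_\rho}$ by $\prod_Qe^{\pm\ell^de_Q/2}$ changes $\rho$ into $\rho\mp1$. Theorem~\ref{thm:eff} therefore gives
\begin{equation}\label{eq:z}
\mathfrak z(\chi_{p,\pm})=\exp\bigl\{-\ell^d\bigl[F_L(\rho\mp1,p)\pm\tfrac12t_p-f_L(\rho)\bigr]\bigr\}
\le e^{-\ell^d(D_p-2/\ell)}\;,
\end{equation}
where $D_p=\Phi_\rho(t_p)-\min\{0,\sigma/2\}$ if $p$ is regular, and $D_p=1+|z|^2$ otherwise.

\smallskip\noindent\emph{Bad blocks.}
Call $p$ \emph{near} if it is regular and $\sqrt{t_p}$ is within $\delta/2$ of $\{0,1\}$, and \emph{far} otherwise. By Lemma~\ref{lem:Phi}, if $c'$ is small enough, then $D_p\ge c\delta^2(1+|z|^2)$ for far $p$, and $D_p\ge-\sigma_0$ for near $p$. A bad block lying in a near cell must satisfy $|e_Q-t_p|\ge\delta$. In any cell $p$,
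\[
1+|y_Q|\lesssim(1+|z|^2)\,e^{\ell^d|e_Q-t_p|/4}\;.
\]
It follows that
\[
(1+|y_Q|)1_{\{Q\text{ is bad}\}}\le C\sum_{p,\pm}(1+|z|^2)\,\theta_p\,\chi_{p,\pm}(y_Q)\;,
\]
with $\theta_p=1$ for far $p$, and $\theta_p=e^{-\delta\ell^d/4}$ for near $p$. We multiply these inequalities over $Q\in\mathcal Q$, expand, and apply~\eqref{eq:chess} and~\eqref{eq:z}. The sum over $p$ costs a factor of order $\eta^{-n/2}$ per block, which is absorbed because $\ell\ge\eta^{-\eps}$. Thus
\begin{equation}\label{eq:bad}
\E_\rho\prod_{Q\in\mathcal Q}(1+|y_Q|)1_{\{Q\text{ is bad}\}}\le e^{-c\delta^2\ell^d|\mathcal Q|}\;.
\end{equation}
This implies~\eqref{eq:c1}, since $d\ge2$.

\smallskip\noindent\emph{The values $\sigma=\pm\sigma_0$.}
If $\sigma=\sigma_0$, a block of non-zero type lies in a cell with $t_p\ge\frac12$. If $\sigma=-\sigma_0$, a block of type $0$ lies in a cell with $t_p\le\frac12$. In both cases $D_p\ge\sigma_0/4$, and there are at most $C\eta^{-n/2}$ such cells. The indicator of a cell is bounded by $\chi_{p,+}+\chi_{p,-}$. The last assertion of the theorem thus follows from~\eqref{eq:chess}, \eqref{eq:z} and~\eqref{eq:bad}.

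\smallskip\noindent\emph{Adjacent blocks.}
If adjacent blocks $Q,Q'$ have two different types, then some component of $\av_{Q'}\phi-\av_Q\phi$ exceeds $(4n\eta)^{-1/2}$ in absolute value. By telescoping, this component equals $\int_\T h\cdot\nabla\phi$, where $|h|\le\ell^{1-d}$ and $h$ is supported on the edges that start in $Q\cup Q'$ and are parallel to the direction from $Q$ to $Q'$.

Consider $k$ distinct adjacent pairs. Each edge lies in at most two of the supports, so any signed sum of the $k$ functions $h$ has squared $L^2$-norm at most $4k$. By~\eqref{eq:gd} and Chernoff's bound, the probability that each of these pairs has two different types is at most $(2n)^ke^{-k/(32n\eta)}$.

\smallskip\noindent\emph{Peierls argument.}
Call an adjacent pair \emph{broken} unless its two blocks are of the same type. Suppose that $k$ given pairs are broken. Then either they contain at least $k/(4d)$ bad blocks, or at least half of them have two different types. By~\eqref{eq:bad} and the previous bound, this has probability at most $e^{-2\ell k}$ for small $\eta$.

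Let $Q\ne Q'$ lie in a common two-dimensional coordinate slice of the torus of blocks. If they are not of the same type, the broken pairs separate them in this slice. There is then a dual cycle of broken pairs, of some length $k$, which surrounds $Q$, surrounds $Q'$, or winds around the slice. In each case it passes within $Ck$ blocks of $Q$ or $Q'$. There are at most $Ck^24^k$ such cycles. Any two blocks are joined by at most $d$ moves along coordinate directions. The probability that they are not of the same type is thus at most $Cd\sum_{k\ge1}k^24^ke^{-2\ell k}\le e^{-\ell}$. This proves~\eqref{eq:c2}. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

We prove the theorem with $10\delta$ in place of $\delta$. Fix a block $Q$. By Theorem~\ref{thm:conc} and continuity, for each $L\ge L_0$ there is $\rho_L\in[\rho_*-\sigma_0,\rho_*+\sigma_0]$ at which $Q$ is of type $0$ with probability $\frac12$. By symmetry and~\eqref{eq:c1}, each non-zero type then has probability at least $(\frac12-e^{-\ell})/(2n)$.

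Let $\bar y=(\bar z,\bar e)$ be the mean of $y_{Q'}$ over a finite family of blocks. If $Q$ is of type $\tau$, then $|\bar y-y^\tau|\le4\delta+D$, where $D$ is the mean over $Q'$ of
\[
(2+|y_{Q'}|)\,1_{\{Q\text{ and }Q'\text{ are not of the same type}\}}\;.
\]
By~\eqref{eq:c1} and~\eqref{eq:c2}, the expectation of $D$ is at most $Ce^{-\ell}$. Markov's inequality gives
\begin{equation}\label{eq:mix}
\Prob_{\rho_L}\{|\bar y-y^\tau|\le5\delta\}\ge\frac1{5n}\qquad\text{for every }\tau\;.
\end{equation}

We pass to a subsequence along which $\rho_L\to\rho_c$, and we let $r_c$ be given by~\eqref{eq:r}. By~\eqref{eq:c1}, $\E_{\rho_L}|\phi(0)|^2$ is bounded in $L$, so we may also assume that $\Prob_{\rho_L}$ converges weakly to a measure $\Prob$. The specification has finite range, and is continuous in $\rho$ and in the boundary values. Hence $\Prob$ is a Gibbs measure at $\rho_c$. It is invariant under translations and under signed permutations of the components. It has a finite second moment, and it satisfies~\eqref{eq:mix} because the event there is closed.

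By the ergodic theorem, the means $\bar y$ over large cubes converge under $\Prob$ to a limit $y_\infty$. This limit is the conditional expectation of $(\sqrt\eta\,\phi(0),\eta\Wick{|\phi(0)|^2}_*)$ given the invariant $\sigma$-field. The events
\[
\Omega_\tau=\{|y_\infty-y^\tau|\le5\delta\}
\]
are invariant tail events, of probability at least $1/(5n)$. Therefore $\langle\cdot\rangle^\tau=\Prob(\cdot\,|\Omega_\tau)$ is a translation-invariant Gibbs measure~\cite[Chapters~7 and~14]{Geo}. Under this measure, the mean of $(\sqrt\eta\,\phi(0),\eta\Wick{|\phi(0)|^2}_*)$ is within $5\delta$ of $y^\tau$. The measure $\langle\cdot\rangle^0$ is even. Since $\sqrt\eta\,\phi=\varphi/v$, this proves the claims on Gibbs measures.

Finally, we apply~\eqref{eq:mix} to the family of all blocks, with $\tau=0$ and $\tau=1$. Since
\[
f_L(\rho_L+s)-f_L(\rho_L)=-|\T|^{-1}\log\E_{\rho_L}e^{-s|\T|\bar e/2}\;,
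\]
we obtain for $s>0$
\begin{equation}\label{eq:kink}
\begin{aligned}
f_L(\rho_L+s)-f_L(\rho_L)&\le\tfrac52\delta s+L^{-d}\log(5n)\;,\\
f_L(\rho_L-s)-f_L(\rho_L)&\le-\tfrac12(1-5\delta)s+L^{-d}\log(5n)\;.
\end{aligned}
\end{equation}
The $f_L$ are concave, so their convergence is locally uniform. The derivative of the limit thus jumps by at least $\frac12(1-10\delta)$ at $\rho_c$. Up to an affine function, $f$ equals $M^d$ times this limit. By~\eqref{eq:r}, derivatives are multiplied by $M^d/(gM^{d-2})=v^2$. \qed

\subsection{Proof of Corollaries~\ref{cor:range} and~\ref{cor:cont}}

As $m\to0$, the integral $\int(\omega_1+m^2)^{-2}\dxi$ is equivalent to $(4\pi m^2)^{-1}$ for $d=2$, and to $(8\pi m)^{-1}$ for $d=3$. For $d=4$, it equals $(8\pi^2)^{-1}\log(1/m)+O(1)$. Inserting this in~\eqref{eq:gap} gives the asymptotics of $M$.

The condition $\lambda\ge\kappa_dg^2$ means that $M\le1$. Since $\lambda/g=\kappa\eta$, we have $\eta\lesssim\lambda/g$. This gives Assumption~\ref{ass} for $d=2$. For $d=3$, we have $M=g/\eta\ge g$, so that $\Lambda\lesssim|\log g|$, and it suffices to take $C=1/\eps$. For $d=4$, we have $\eta=g$ and $\Lambda\lesssim g^{-8\pi^2c_\delta}$. This proves Corollary~\ref{cor:range}.

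For Corollary~\ref{cor:cont}, fix $\eta$ and let $a=2^{-k}\to0$. Then $\kappa\to(n-1)/(2\pi)$, while $\ell$, $L_0$ and $\sigma_0$ do not depend on $a$. At fixed $L$, differences of values of $f_L$ converge to those of $f_L^{\rm c}$. This is the classical convergence of the lattice approximation~\cite{GRS}. Its proof only needs the leading part of the polynomial to be positive definite, and applies to $n$ components without change.

By~\eqref{eq:c1}, the derivative $f_L'=\frac12\E_\rho e_Q$ is bounded on $[\rho_*-2\sigma_0,\rho_*+2\sigma_0]$, uniformly in $a$ and $L$. This gives the equicontinuity. We can then pass to the limit in~\eqref{eq:kink} for $s\le\sigma_0$, first as $a\to0$ and then as $L\to\infty$, along subsequences for which the $\rho_L$ converge. \qed

\appendix

\section{Dyadic averages}

The following lemma is a lattice form of duality between Besov spaces.

\begin{lemma}\label{lem:pair}
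For any random fields $Z$ and $F$ on $\T$,
\begin{align*}
|(Z,F)|&\lesssim\bigl(\norm F_{4/3}+\norm{\nabla F}_{4/3}\bigr)\sum_{j=0}^Ja_j\norm{\Pi_jZ}_4\;,\\
|(Z,F)|&\lesssim\bigl(\norm F_{6/5}+\norm{\nabla F}_1^{3/4}\norm F_{6/5}^{1/4}\bigr)\sum_{j=0}^Ja_j^{3/4}\norm{\Pi_jZ}_{24}\;.
\end{align*}
\end{lemma}

\begin{proof}
The $\Pi_j$ are nested orthogonal projections, and $\Pi_0$ is the identity. Hence
\[
(Z,F)=(\Pi_JZ,F)+\sum_{j=0}^{J-1}(\Pi_jZ,F-\Pi_{j+1}F)\;.
\]
The Poincar\'e inequality on cubes gives $\norm{F-\Pi_jF}_q\lesssim a_j\norm{\nabla F}_q$ for $q\ge1$. The first bound follows by H\"older's inequality. For the second one, we use in addition
\[
\norm{F-\Pi_jF}_{24/23}\le\norm{F-\Pi_jF}_1^{3/4}\bigl(2\norm F_{6/5}\bigr)^{1/4}\;.\qedhere
\]
\end{proof}

\section{Wick calculus}\label{app:wick}

We use four standard facts, see~\cite{Jan} and the appendix of~\cite{BN}.
\begin{enumerate}
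\item \emph{Binomial formula.} One has $\Wick{(x+y)^\alpha}=\sum_{\beta\le\alpha}\binom\alpha\beta\Wick{x^{\alpha-\beta}}\,y^\beta$.
\item \emph{Martingale property.} A Wick monomial of a Brownian motion, ordered with its current variance, is a martingale.
\item \emph{Equivalence of moments.} On polynomials of bounded degree in a Gaussian process, all $L^q$-norms with $2\le q<\infty$ are equivalent.
\item \emph{Wick's theorem.} The expectation of a product of Wick monomials is a sum over pairings, in which no monomial is paired with itself.
\end{enumerate}

Set $\zeta=\frac12,1,2$ for $d=2,3,4$ respectively. With $|x|$ the distance on $\T$, define
\[
h(x)=1+(a+|x|)^{-\zeta}\;,\qquad\varpi(x)=e^{-c\mu|x|}\;.
\]
The kernel of $(-\Delta+m^2)^{-1}$ is non-negative and decreasing in $m$. By the standard bounds on the massive lattice Green function, it is at most $\Theta h\varpi$ for all $m\ge\mu$. Furthermore,
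\begin{equation}\label{eq:h3}
\int_\T h^3\varpi\le\Theta\;.
\end{equation}
Indeed, the singularity at the origin contributes $O(1)$ for $d=2$, $O(\log(e/a))$ for $d=3$, and $O(a^{-2})$ for $d=4$. This is where the form of $\Lambda$ comes from.

\begin{lemma}[Bound on graphs]\label{lem:graph}
Consider a connected multigraph without loops, on a bounded number of vertices, all of degree at most $4$. Assume that it does not consist of two vertices joined by four edges. Assign to each edge $\{x,x'\}$ the weight $(h\varpi)(x-x')$. Then the integral of the product of the weights, over all vertices but one, is at most $\Theta$.
\end{lemma}

\begin{proof}
A set of $k\ge3$ vertices spans at most $2k\le3(k-1)$ edges. Two vertices span at most three edges, by connectedness and by assumption. By the theorem of Nash-Williams~\cite{NW}, a multigraph in which any $k$ vertices span at most $3(k-1)$ edges is a union of three forests. We extend these forests to spanning trees $\mathcal T_1,\mathcal T_2,\mathcal T_3$.

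Each edge lies in at least one and at most three of the trees. Since $h\ge1\ge\varpi$, the product of the weights is at most
\[
\prod_{l=1}^3\ \prod_{\{x,x'\}\in\mathcal T_l}(h\varpi^{1/3})(x-x')\;.
\]
By H\"older's inequality, the integral is at most $(\int_\T h^3\varpi)^{k_0-1}$, where $k_0$ is the number of vertices. We conclude by~\eqref{eq:h3}.
\end{proof}

\section{Some technical proofs}\label{app:tech}

\subsection{Proof of Lemma~\ref{lem:Phi}}

We have $\Phi_\rho(t)=\frac t2(\rho+q(t))$, where
\[
q(t)=\frac{\kappa t}2+(n-1)\int_0^1\!\!\int\Bigl[\frac1{\omega+st}-\frac1{\omega+1}\Bigr]\dxi\,ds\;.
\]
Thus $\rho_*=-q(1)$, and the formula for $\kappa$ says that $q'(1)=0$. Moreover
\[
q''(t)=2(n-1)\int_0^1\!\!\int\frac{s^2\dxi\,ds}{(\omega+st)^3}
\]
is positive. Restricting the integral to $|\xi|\le1$ shows that $q''\ge c$ on $(0,2]$, and in the same way that $\kappa\ge c$. Hence $q(t)-q(1)\ge c\min\{|t-1|,(t-1)^2\}$. Finally, $\omega\asymp|\xi|^2$ shows that $\kappa$ and $|q(1)|$ are $O(1)$ for $d\le3$, and $O(\log(e/a))$ for $d=4$. \qed

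\subsection{Proof of Lemma~\ref{lem:wick}}

By the binomial formula, $\Wick{\Psi^\alpha}(x)$ is a linear combination of terms $\Wick{\psi^{\alpha-\beta}}(x)\,Y^\beta(x)$. We represent such a term by a vertex $x$ with $|\alpha-\beta|$ free legs. For each factor $Y$, we join $x$ by an edge to a new vertex, which has three free legs and carries a coefficient $O(\eta)$. By Wick's theorem, expectations are sums over pairings of the free legs, which create no loops. Each edge has a weight of at most $\Theta h\varpi$, uniformly in the time variables.

\smallskip\noindent\emph{Expectations.}
For $|\alpha|=2$, the term without $Y$ has mean zero. The other terms give graphs covered by Lemma~\ref{lem:graph}, since $x$ has degree $2$. This shows that $|\E\Wick{\Psi^\alpha}|\le\eta\Theta$, and likewise that $\norm Y_2^2\le\eta^2\Theta$.

In $\E\Wick{P(\Psi)}$, the term without $Y$ vanishes. The term linear in $Y$ equals $-(X(1),Y)=-2\cS$, by the martingale property. The other terms give graphs with at least three vertices. Therefore $T_4=\cS_0-\cS+O(\eta^3\Theta)$. By Wick's theorem,
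\[
\cS=\frac18\sum_i\int_\T\Bigl[6\kappa^2\eta^4C_i(x)^4+2\eta^2\sum_{k\ne i}C_i(x)^2C_k(x)^2\Bigr]\;.
\]
The difference between $C_i(x)$ and the unit-mass kernel has a Fourier transform of constant sign. It is thus bounded by its absolute value at $x=0$, which is at most $\Theta$. By~\eqref{eq:h3}, we get $|\cS-\cS_0|\le\eta^2\Theta$.

\smallskip\noindent\emph{Dyadic averages.}
By the equivalence of moments, it suffices to bound $L^2$-norms. Averaging the covariance over a cube gives $\norm{\Pi_j\psi}_2^2\le\Theta a_j^{-1}$. For $d=4$, this uses $1/a\le\ell$. Together with $\norm Y_2\le\eta\Theta$, this proves the bound on $\Pi_j\Psi$.

Now let $Z$ be either $\Wick{\Psi^\alpha}$ with $|\alpha|=2$, or $\eta^{-1}\Xi_i$. For $|x|\lesssim a_j$, we have $a_j^{-\zeta}\lesssim(h\varpi)(x)$. Hence
\[
\norm{\Pi_jZ}_2^2\lesssim a_j^{\zeta-d}\int_\T(h\varpi)(x)\,\bigl|\E[Z(0)Z(x)]\bigr|\;.
\]
The factor $h\varpi$ adds an edge between $0$ and $x$. All resulting graphs are connected, and their degrees are at most $4$. For $Z=\Wick{\Psi^\alpha}$, the vertices $0$ and $x$ have degree $3$. For $Z=\eta^{-1}\Xi_i$, each term of $Z$ contains a factor $Y$, so that the graphs have at least four vertices. In both cases Lemma~\ref{lem:graph} applies, and gives
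\[
a_j\norm{\Pi_jZ}_2\le\Theta a_j^{1-(d-\zeta)/2}\;.
\]
For $d=2$, the exponent equals $\frac14$, and the sum over $j$ is bounded uniformly in $a$. For $d=3$ and $d=4$, the exponent vanishes, and the number of terms is $J+1\lesssim\Lambda\le\ell$. \qed

\begin{thebibliography}{99}
\small
\bibitem{ASYZ} P. Arnold, S. R. Sharpe, L. G. Yaffe and Y. Zhang. Weakly first-order phase transitions: the $\epsilon$ expansion vs numerical simulations in the cubic anisotropy model. \emph{Phys. Rev. Lett.} 78 (1997).
\bibitem{BG} N. Barashkov and M. Gubinelli. A variational method for $\Phi^4_3$. \emph{Duke Math. J.} 169 (2020).
\bibitem{BN} N. Berglund and R. Nader. Concentration estimates for slowly time-dependent singular SPDEs on the two-dimensional torus. arXiv preprint (2022).
\bibitem{BC} M. Biskup and L. Chayes. Rigorous analysis of discontinuous phase transitions via mean-field bounds. \emph{Comm. Math. Phys.} 238 (2003).
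\bibitem{BCK} M. Biskup, L. Chayes and S. A. Kivelson. Order by disorder, without order, in a two-dimensional spin system with $O(2)$ symmetry. \emph{Ann. Henri Poincar\'e} 5 (2004).
\bibitem{CGW} A. Chandra, T. S. Gunaratnam and H. Weber. Phase transitions for $\phi^4_3$. \emph{Comm. Math. Phys.} 392 (2022).
\bibitem{CW} S. Coleman and E. Weinberg. Radiative corrections as the origin of spontaneous symmetry breaking. \emph{Phys. Rev. D} 7 (1973).
\bibitem{DPD} G. Da Prato and A. Debussche. Strong solutions to the stochastic quantization equations. \emph{Ann. Probab.} 31 (2003).
\bibitem{vES} A. C. D. van Enter and S. B. Shlosman. First-order transitions for $n$-vector models in two and more dimensions: rigorous proof. \emph{Phys. Rev. Lett.} 89 (2002).
\bibitem{Fol} H. F\"ollmer. An entropy approach to the time reversal of diffusion processes. In \emph{Stochastic Differential Systems}, Springer, 1985.
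\bibitem{FILS} J. Fr\"ohlich, R. Israel, E. H. Lieb and B. Simon. Phase transitions and reflection positivity. I. \emph{Comm. Math. Phys.} 62 (1978).
\bibitem{FSS} J. Fr\"ohlich, B. Simon and T. Spencer. Infrared bounds, phase transitions and continuous symmetry breaking. \emph{Comm. Math. Phys.} 50 (1976).
\bibitem{Geo} H.-O. Georgii. \emph{Gibbs Measures and Phase Transitions}. De Gruyter, 1988.
\bibitem{GST} B. Gess, K. Seong and P. Tsatsoulis. Low temperature expansion for the Euclidean $\Phi^4_2$-measure. arXiv:2404.14539.
\bibitem{GW} E. Gildener and S. Weinberg. Symmetry breaking and scalar bosons. \emph{Phys. Rev. D} 13 (1976).
\bibitem{GJS} J. Glimm, A. Jaffe and T. Spencer. Phase transitions for $\varphi^4_2$ quantum fields. \emph{Comm. Math. Phys.} 45 (1975).
\bibitem{GRS} F. Guerra, L. Rosen and B. Simon. The $P(\phi)_2$ Euclidean quantum field theory as classical statistical mechanics. \emph{Ann. of Math.} 101 (1975).
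\bibitem{GPPS} T. S. Gunaratnam, C. Panagiotis, R. Panis and F. Severo. Random tangled currents for $\varphi^4$: translation invariant Gibbs measures and continuity of the phase transition. arXiv preprint (2022).
\bibitem{HLM} B. I. Halperin, T. C. Lubensky and S.-K. Ma. First-order phase transitions in superconductors and smectic-A liquid crystals. \emph{Phys. Rev. Lett.} 32 (1974).
\bibitem{Imb} J. Z. Imbrie. Phase diagrams and cluster expansions for low temperature $P(\phi)_2$ models. I. \emph{Comm. Math. Phys.} 82 (1981).
\bibitem{Jan} S. Janson. \emph{Gaussian Hilbert Spaces}. Cambridge University Press, 1997.
\bibitem{KM} T. Klose and A. Mayorcas. Large deviations of the $\Phi^4_3$ measure via stochastic quantisation. arXiv:2402.00975.
\bibitem{KS} R. Koteck\'y and S. B. Shlosman. First-order phase transitions in large entropy lattice models. \emph{Comm. Math. Phys.} 83 (1982).
\bibitem{LP} J. L. Lebowitz and E. Presutti. Statistical mechanics of systems of unbounded spins. \emph{Comm. Math. Phys.} 50 (1976).
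\bibitem{Leh} J. Lehec. Representation formula for the entropy and functional inequalities. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 49 (2013).
\bibitem{NW} C. St. J. A. Nash-Williams. Decomposition of finite graphs into forests. \emph{J. London Math. Soc.} 39 (1964).
\bibitem{Rud} J. Rudnick. First-order transition induced by cubic anisotropy. \emph{Phys. Rev. B} 18 (1978).
\end{thebibliography}

\end{document}
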